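# Every open four-manifold admits a complete Einstein metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected noncompact smooth 4-manifold carries a complete Einstein metric. The main tool is a handle attachment theorem for Poincaré–Einstein metrics, valid in every dimension $n\ge4$. It also shows that every compact $n$-manifold built from handles of index at most $n-2$ is Poincaré–Einstein, and is the base of a complete Einstein warped product with any prescribed closed Einstein fibre. Finally, a closed manifold of dimension at least three bounds a Poincaré–Einstein manifold if and only if it is null-cobordant.

## 1. Introduction

Which manifolds carry complete Einstein metrics, and which are the bases of Einstein warped products? Both questions are in Besse's book [Be]. For a warped product with Einstein constant $\lambda\ge0$ there is strong rigidity. Case [Ca] showed that the fibre of a complete nontrivial example must have positive Einstein constant. This paper shows that, for $\lambda<0$ and noncompact manifolds, there is instead a great deal of topological freedom.

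Let $X^n$ be compact with boundary and without closed components, and let $x$ be a boundary defining function. A metric $g$ on the interior is *Poincaré–Einstein* (PE) if $\operatorname{Ric}=-(n-1)g$ and $x^2g$ extends to a $C^2$ metric on $X$ inducing a smooth metric on $\partial X$. The conformal class of the latter is the *conformal infinity*. PE metrics are complete.

### Previous results

Closed Einstein 4-manifolds satisfy the Hitchin–Thorpe inequality [Be]. Dai and Wei [DW] proved a noncompact version under hypotheses on the asymptotic geometry. Lohkamp [Lo] constructed complete metrics with $\operatorname{Ric}<0$ on all manifolds of dimension at least three. For the Einstein equation itself, the known existence theorems on open manifolds need special structure:

* a complex structure, as in Cheng–Yau [CY];
* symmetry or self-duality, as in [Be], Böhm [Bö] and Calderbank–Singer [CS];
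* a known metric to perturb (Graham–Lee [GL], Biquard [Bi], Lee [Le]), or cusps to fill (Craig [Cr]).

The strongest general surgery theorem I know is that of Mazzeo and Pacard [MP], who constructed boundary connected sums of PE manifolds. They asked about gluing along submanifolds of positive dimension, and suggested that such metrics, if they exist, are far from the original ones. Gursky and Székelyhidi [GS] showed that every closed conformal manifold of dimension at least three is the conformal infinity of an incomplete Einstein metric on a collar.

### New results

**Theorem 1.** *Every connected noncompact smooth 4-manifold without boundary admits a complete metric with $\operatorname{Ric}=-3g$. For any $\varepsilon>0$, its sectional curvatures can be taken in $[-\frac32-\varepsilon,\varepsilon]$.*

Nothing is assumed about orientability, the ends or finiteness of the topology. The theorem covers every exotic $\mathbb R^4$, every punctured closed 4-manifold, and $Y^3\times\mathbb R$ for every $Y$. Its three-dimensional analogue fails for $S^2\times\mathbb R$.

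**Theorem 2.** *Let $n\ge4$.*

(a) *Every compact $n$-manifold built from handles of index $\le n-2$ admits a PE metric. If the indices are $\le n-3$, the conformal infinity can be taken to have positive Yamabe type.*

(b) *A closed $(n-1)$-manifold is the boundary of a PE manifold if and only if it is null-cobordant.*

(c) *Every connected $n$-manifold with a proper Morse function that is bounded below and has all indices $\le n-2$ admits a complete Einstein metric.*

For $n\ge5$, by Wall [Wa], part (a) applies to every compact connected $X$ such that $\partial X$ is nonempty and connected and $\pi_1(\partial X)\to\pi_1(X)$ is onto. So every closed simply connected manifold of dimension at least five has a complete Einstein metric once a point is removed. Part (b) includes every closed 3-manifold. Part (c) includes $Y\times\mathbb R^2$ for every manifold $Y$ of dimension at least two.

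**Theorem 3.** *Let $X^n$, $n\ge3$, be compact and built from handles of index $\le n-2$. Let $(F^m,g_F)$, $m\ge1$, be any closed connected Einstein manifold. Then $X\times F$ has a PE metric of the form $g+e^{-2f/m}g_F$, with $g$ and $f$ defined on the interior of $X$.*

Thus $g$ is complete, $f$ is nonconstant, and
$$\operatorname{Ric}+\nabla^2f-\tfrac1m\,df\otimes df=-(n+m-1)g .$$
For $m\ge2$, the Einstein constant of the fibre, called $\mu$ in [Ca], is arbitrary.

These results come from a gluing theorem. A PE metric is *nondegenerate* if $\nabla^*\nabla-2\mathring R$ has no $L^2$ kernel on symmetric 2-tensors. Hyperbolic space is nondegenerate [Le].

**Theorem 4.** *Let $(X^n,g)$, $n\ge4$, be a nondegenerate PE manifold, possibly disconnected or empty. Fix a compact set $\mathcal K\subset\operatorname{int}X$, an integer $i\ge0$ and $\varepsilon>0$. Form $X'$ in one of two ways.*

(A) *Let $E$ be a vector bundle of rank $q\ge2$ over a compact manifold $B$ of dimension $n-q\ge1$. Attach the disc bundle $D(E)$ along an embedding $D(E|_{\partial B})\to\partial X$.*

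(B) *Fix an embedding $S^{n-2}\times[-1,1]\to\partial X$. Let $N$ be a closed hyperbolic $(n-1)$-manifold whose injectivity radius at some point is sufficiently large, in terms of the data already fixed. Let $N^\circ$ be the complement of an open ball about that point, and attach $N^\circ\times[-1,1]$ along the embedding.*

*Then $X'$ has a nondegenerate PE metric $g'$ with $\|g'-g\|_{C^i(\mathcal K)}<\varepsilon$. Moreover:*

(i) *If $n=4$, each sectional curvature of $g'$ is within $\varepsilon$ of $[-\frac32,0]$ or of a sectional curvature of $g$.*

(ii) *In case (A) with $q\ge3$, if the conformal infinity of $g$ has positive Yamabe type (or $X$ is empty), then so does that of $g'$.*

Taking $B$ to be a disc attaches any handle of index between $1$ and $n-2$. Taking $B=\Sigma\times[0,1]$ answers the question of Mazzeo and Pacard for nondegenerate metrics and $q\ge2$.

### Method

Near a submanifold of the conformal boundary, $g$ looks like a tube around a totally geodesic $\mathbb H^k\subset\mathbb H^n$. There is a family of Einstein tubes whose cores have any constant curvature in $[-1,0]$. Moving slowly through this family flattens the core, which can then be capped by a very large copy of $B$. The key analytic fact is a Liouville theorem for the whole family (Lemma 3.3).

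Handles of index $n-1$ cannot be attached this way. In dimension four we replace them by the pieces in (B), using hyperbolic 3-manifolds that embed in $S^4$.

The neck is modelled on scalar curvature surgery, as in Gromov–Lawson [GLa] and Ammann–Dahl–Humbert [ADH]. The tubes with $q=2$ are the black hole metrics used in the gluing constructions of Anderson [An] and Fine–Premoselli [FP].

I do not prove Theorem 1 for all open manifolds of dimension $n\ge5$. The conformal infinity is also not prescribed, and in general it cannot be [GH].

## 2. Preliminaries

Put $d=n-1\ge3$ and $\alpha=\frac12$. On functions, $\Delta=\operatorname{tr}\nabla^2$. Let $L=\Delta_L+2d$, where $\Delta_L$ is the Lichnerowicz Laplacian. If $\operatorname{Ric}=-dg$, then $L=\nabla^*\nabla-2\mathring R$.

Hölder norms are computed on balls of a fixed small radius, after pulling back by the exponential map. No lower bound on the injectivity radius is therefore needed. For a defining function $\rho$, put $C^{i,\alpha}_s=\rho^sC^{i,\alpha}$.

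We use two published results.

**Fredholm theory** (Lee [Le, Theorem C and Proposition D]). *Let $g$ be asymptotically hyperbolic and conformally compact of class $C^{2,\alpha}$. No $s\in(0,d)$ is an indicial root of $L$. For such $s$, the map $L:C^{2,\alpha}_s\to C^{0,\alpha}_s$ is Fredholm of index zero, and its kernel is the $L^2$ kernel. For $|\nu|<d/2$, the kernel of $L$ on the weighted Sobolev space $x^\nu H^2$ is also the $L^2$ kernel.*

**Boundary regularity** (Chruściel–Delay–Lee–Skinner [CDLS, Theorem A and Lemma 3.1]). *Let $g$ be PE, and let $\hat g$ be a smooth representative of its conformal infinity. After pulling back by a $C^1$ collar diffeomorphism that fixes the boundary and is smooth in the interior,*
$$g=x^{-2}(dx^2+G_x),\qquad G_x=\hat g+x^2G^{(2)}+O(x^3).\tag{2.1}$$
*Here $G^{(2)}$ is smooth, and the remainder estimate persists under $x\partial_x$ and tangential derivatives.*

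We always put PE metrics in this form. The collar diffeomorphism can be extended so as to fix any given compact subset of the interior.

## 3. The model spaces

Fix $q\ge2$ and $k=n-q\ge1$, and put $l=q-1$, so that $k+l=d$. For $\kappa\in[0,1]$, let $\gamma_\kappa$ be the complete metric of constant curvature $-\kappa$ on $\mathbb R^k$. Let $M_\kappa$ be $\mathbb R^q\times\mathbb R^k$ with the metric
$$dr^2+a(r)^2g_{S^l}+b(r)^2\gamma_\kappa .$$
Einstein metrics of this type are known [Bö]. We derive the properties that we need.

**Lemma 3.1.** *There are functions $a(r,\kappa)$ and $b(r,\kappa)$ for which $M_\kappa$ is complete with $\operatorname{Ric}=-dg$. The functions $a/r$ and $b$ are smooth in $(r^2,\kappa)$ and equal $1$ at $r=0$. For $\kappa=1$, we have $a=\sinh r$ and $b=\cosh r$. As $r\to\infty$, both $e^{-r}a$ and $e^{-r}b$ have expansions*
$$c_0(\kappa)+c_2(\kappa)e^{-2r}+O(e^{-3r}),\qquad c_0>0,$$
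*which are uniform in $\kappa$ and may be differentiated in $r$ and $\kappa$.*

*Proof.* Put
$$u=a'/a,\quad v=b'/b,\quad \xi=a^{-2},\quad \tau=\kappa b^{-2},\quad H=lu+kv,\quad J=a^lb^k .$$
The tangential Einstein equations are
$$u'=d+(l-1)\xi-Hu,\qquad v'=d-(k-1)\tau-Hv,\tag{3.1}$$
and the radial equation is $H'=d-lu^2-kv^2$.

Write $a=r+r^3A_1$, $b=1+r^2A_2$ and $D=r\partial_r$. Then (3.1) becomes
$$\begin{aligned}(D+3)(D+2l)A_1+k(D+2)A_2&=d+r^2F_1,\\ (D+2)(D+q)A_2&=d-(k-1)\kappa+r^2F_2,\end{aligned}$$
where $F_1,F_2$ are analytic in $r^2,\kappa,A_i,DA_i$. All indicial roots are negative. The Briot–Bouquet theorem therefore gives a unique solution analytic in $(r^2,\kappa)$ near $r=0$.

For this solution $\operatorname{Ric}+dg=e(r)\,dr^2$. The Bianchi identity gives $(J^2e)'=0$, so $e=0$ and the radial equation holds.

The identities
$$(Jv)'=J\big(d-(k-1)\tau\big),\qquad \big(J(u-v)\big)'=J\big((l-1)\xi+(k-1)\tau\big)$$
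show that $b\ge1$ and $u>v>0$ for $r>0$. Since $H'\le d-H^2/d$, the solution exists for all $r$, and $\limsup H\le d$. Now $v'\ge q-Hv$ gives $\liminf v>0$, so $\xi,\tau\to0$. By (3.1),
$$(u-v)'=-H(u-v)+o(1),\qquad H'=d^2-H^2+o(1).$$
Hence $u,v\to1$.

Together with $\xi'=-2u\xi$ and $\tau'=-2v\tau$, equations (3.1) form an autonomous system for $Y=(u-1,v-1,\xi,\tau)$. Its linearization at $0$ is diagonalizable, with eigenvalues $-2,-2,-d,-2d$. By compactness of $[0,1]$, all our solutions enter a small neighbourhood of this sink by a common time. Variation of constants, applied to the system and its $\kappa$-derivatives, gives $Y=e^{-2r}Y_2(\kappa)+O(e^{-3r})$ with all derivatives. Integrating $u$ and $v$ gives the expansions. ∎

Define
$$\beta=1-v^2-\tau,\qquad P=uv-1,\qquad Q=b''/b-1.$$
In an orthonormal frame adapted to the radial, sphere and core directions, the curvature operator is diagonal. Write its eigenvalues as $-1+W_{ij}$. The Einstein equation says $\sum_{j\ne i}W_{ij}=0$ for each $i$. This gives the following values, for the types of plane that occur.

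| plane | $W_{ij}$ |
|---|---|
| core–core | $\beta$ |
| sphere–core | $-P$ |
| radial–core | $-Q$ |
| radial–sphere | $kQ/l$ |
| sphere–sphere | $1+\xi-u^2=\dfrac{k(lP-Q)}{l(l-1)}$ |

It also gives
$$(k-1)\beta=lP+Q.\tag{3.2}$$

**Lemma 3.2.** *We have $0\le Q\le P$ and $2P\le(d-2)\beta$. Put $V=2+2nP$. Then every trace-free symmetric 2-tensor $h$ satisfies*
$$2\langle\mathring Rh,h\rangle\le V|h|^2,\tag{3.3}$$
*and*
$$(\Delta+V)\,b^{1-d}\le0.\tag{3.4}$$

*Proof.* At $r=0$ we have $P=Q=(k-1)(1-\kappa)/q$. If this number is zero, then $a=\sinh r$ and $b=\cosh r$ by uniqueness, so $P=Q=0$ and $\beta\ge0$.

Otherwise, differentiate the definitions to get
$$\beta'=-2v(Q+\beta),\qquad P'=-(u+v)P+(u-kv/l)Q.$$
With (3.2) and $Z=P-Q$, these become
$$(b^dQ)'=l(u-v)\,b^dZ,\qquad (a^{l+1}b^{1-l}Z)'=\frac{(l-1)d}{l}\,v\,a^{l+1}b^{1-l}Q.$$
As long as $Q>0$, the second equation gives $Z\ge0$, and then the first shows that $b^dQ$ is nondecreasing. Hence $0<Q\le P$ everywhere.

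If $l=1$, then $Z=0$, and (3.2) reads $2P=(d-2)\beta$. If $l\ge2$, then $2P\le(k-1)\beta\le(d-2)\beta$.

The table now shows that $-W_{ij}\le P$ for all $i\ne j$. Since the row sums of $W$ vanish, a trace-free $h$ satisfies
$$\langle\mathring Rh,h\rangle=|h|^2-\sum_{i<j}W_{ij}\big[(h_{ii}-h_{jj})^2+2h_{ij}^2\big]\le(1+nP)|h|^2 .$$
This is (3.3).

Finally, $\Delta\log b=d-(k-1)\tau$ and $\beta+v^2+\tau=1$. Therefore
$$-b^s\Delta b^{-s}=sd\,\beta+s(d-s)v^2+sq\,\tau.\tag{3.5}$$
For $s=d-1$, the right side minus $V$ equals
$$n\big((d-2)\beta-2P\big)+(d-3)v^2+\big((d-1)q-2\big)\tau\ \ge\ 0 .$$
This is (3.4). ∎

We record two consequences. If $n=4$, the model is either hyperbolic or has curvature eigenvalues $-1+\beta$ and $-1-\beta/2$, with $0\le\beta\le1$. Hence
$$-\tfrac32\le\sec\le0\qquad(n=4).\tag{3.6}$$
If $l\ge2$, then $\xi\ge u^2-1$ and $\tau\le1-v^2$, so $\xi-\tau\ge u^2+v^2-2\ge2P\ge0$. Hence
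$$\kappa\,a^2\le b^2\qquad(q\ge3).\tag{3.7}$$

For $q=1$ we use only the model $M_1=\mathbb H^n$, with $r$ the distance to a totally geodesic hyperplane. Here $k=d$, $\kappa=1$, $b=\cosh r$ and $P=\beta=0$. Statements (3.3)–(3.6) still hold.

**Lemma 3.3.** *On any model, a solution of $Lh=0$ with $|h|\le Cb^{-3/2}$ vanishes.*

No decay is assumed along the core.

*Proof.* The isometries that preserve $r$ act transitively on each level set of $r$. Let $\mathcal H$ be the $C^\infty_{\rm loc}$ closure of the orbit of $h$ under these isometries. It is compact by elliptic estimates, and its elements satisfy the hypotheses.

All suprema below are taken over $\mathcal H$ as well as over points. Such a supremum is attained if $r$ is restricted to a compact interval, or if the quantity is nonnegative and tends to zero uniformly as $r\to\infty$.

The trace satisfies $\Delta\operatorname{tr}h=2d\operatorname{tr}h$, so it vanishes by the maximum principle. For $h'\in\mathcal H$ and $f=|h'|$, the Bochner formula and (3.3) give
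$$(\Delta+V)f\ge f\,|\nabla(h'/f)|^2\ge0\qquad\text{where }f>0.\tag{3.8}$$

Let $\varphi=b^{1-d}$ and $\psi=b^{-5/4}$. Since $\frac54(d-\frac54)>2$ and $V\to2$ at infinity, (3.5) gives $R>0$ such that $(\Delta+V)\psi<0$ on $\{r\ge R\}$.

For $\eta>0$, the quotient $f/(\varphi+\eta\psi)$ tends to zero as $r\to\infty$. By (3.4) and (3.8), it has no positive maximum in $\{r>R\}$. Letting $\eta\to0$ shows that $c=\sup f/\varphi$ is finite and is attained in $\{r\le R\}$ by some $h'\in\mathcal H$.

Suppose $c>0$. The strong maximum principle gives $f\equiv c\varphi$. Then (3.4) and (3.8) force $h'/f$ to be parallel. The curvature operator is invertible for large $r$, so a parallel symmetric 2-tensor is a multiple of the metric. But $h'/f$ is trace-free and has norm one. This contradiction shows that $c=0$. ∎

## 4. Approximate Einstein metrics

We construct a sequence of metrics $g_j$ on $X'$.

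In case (B), it suffices to treat an arbitrary sequence $N_j$ with injectivity radius greater than $3j+1$ at the marked point, and to prove the conclusion for large $j$. In that case set $q=1$, let $B$ be $N_j$ minus the open ball of radius $3j$, and let $E$ be the trivial line bundle.

In both cases put $\Sigma=\partial B\subset\partial X$ and $k=\dim B$. Constants are independent of $j$, and $o(1)$ refers to $j\to\infty$.

**Coordinates near $\Sigma$.** Write $g$ as in (2.1). Using the normal exponential map of $\hat g$, identify a neighbourhood of $\Sigma$ in $\partial X$ with a neighbourhood of the zero section in $E|_\Sigma$. Let $z$ be the fibre variable and $g_\Sigma$ the induced metric.

The normal connection defines a metric $\hat g_0=g_\Sigma+|Dz|^2$, which agrees with $\hat g$ at $z=0$. Define $\varrho$, $t$ and $r$ by
$$\varrho=e^{-t}=(x^2+|z|^2)^{1/2},\qquad x=\varrho\operatorname{sech}r .$$
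These coordinates are valid for $t\ge t_0$, where $t_0$ is fixed and large. In them,
$$g_0:=x^{-2}(dx^2+\hat g_0)=dr^2+\sinh^2r\,g_S+\cosh^2r\,(dt^2+e^{2t}g_\Sigma).$$
Here $g_S$ is the round metric on the fibres of the unit sphere bundle, extended by zero on horizontal vectors. It is absent when $q=1$.

**The core.** Let $\widehat B=([t_0,3j]\times\Sigma)\cup B$, and set $t=3j$ on $B$. Extend $E$, with its metric and connection, over $\widehat B$. On the cylinder use the pullback from $\Sigma$. On $B$ use a fixed extension, which in case (B) is the trivial one.

Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Put $\sigma(t)=\chi(t/j-2)$.

In case (A), fix a metric $g_B$ that is a product near the boundary and induces $g_\Sigma$. Put $w(t)=\exp\int_0^t\sigma$ and $\kappa=\sigma^2$, and define
$$\gamma_j=dt^2+w^2g_\Sigma\ \text{ on the cylinder},\qquad \gamma_j=w(3j)^2g_B\ \text{ on }B.$$

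In case (B), put $\kappa=1$. Let $\gamma_j$ be the hyperbolic metric on $B$, and on the cylinder set
$$\gamma_j=dt^2+\sigma e^{2t}g_\Sigma+(1-\sigma)\sinh^2t\;g_{S^{d-1}} .$$

All derivatives of $\sigma$ are $o(1)$, and on $\{t\ge j\}$ the cross-sections have scale at least a constant times $e^j$. So on that set the following quantities are uniformly $o(1)$, together with all their $\gamma_j$-covariant derivatives:
$$\operatorname{Rm}(\gamma_j)-\operatorname{Rm}_{-\kappa},\qquad\nabla\kappa,\qquad\text{the curvature of }E.\tag{4.1}$$
Here $\operatorname{Rm}_c$ denotes the tensor of constant curvature $c$. The same holds within any fixed distance of $\{t\ge j\}$.

**The metric.** On the total space of $E$ over $\{t\ge j+1\}$, put
$$g_j=dr^2+a(r,\kappa)^2g_S+b(r,\kappa)^2\gamma_j.\tag{4.2}$$
This is smooth across the zero section, and it equals $g_0$ where $t\le2j$. On $\{j\le t\le j+1\}$, put
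$$g_j=\chi(t-j)\,g+(1-\chi(t-j))\,g_0 .$$
On the rest of $X$, put $g_j=g$.

Compactify the fibres of $E$ using the defining function $\operatorname{sech}r$. The resulting manifold is diffeomorphic to $X'$, by a map that fixes $\mathcal K$ when $j$ is large.

Let $\rho=\operatorname{sech}r$ on $\{t\ge t_0\}$. Extend it, independently of $j$, to a defining function $\rho\le1$. Near $\Sigma$ in the original manifold, $\rho=x/\varrho$. By (2.1) and Lemma 3.1, $\rho^2g_j$ is a smooth metric on $X'$ plus an $O(\rho^3)$ remainder of the kind in (2.1).

Put $\mathcal E_j=\operatorname{Ric}(g_j)+dg_j$.

**Lemma 4.1.** *The metrics $g_j$ have the following properties.*

(a) *$\operatorname{Rm}$, $\nabla\log\rho$ and all their covariant derivatives are bounded uniformly in $j$.*

(b) *$|\operatorname{Rm}-\operatorname{Rm}_{-1}|+\big||\nabla\log\rho|^2-1\big|+|\Delta\log\rho+d|\le C\rho$.*

(c) *$|\mathcal E_j|+|\nabla\mathcal E_j|\le\varepsilon_j\rho^2$, where $\varepsilon_j\to0$.*

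(d) *Suppose $\rho(p_j)\ge c>0$. After passing to a subsequence, one of two things happens. Either the points $p_j$ stay in a compact subset of $\operatorname{int}X$, or $(g_j,\rho,p_j)$ converges smoothly to $(M_\kappa,\operatorname{sech}r,p)$ for some model, after pulling back by local diffeomorphisms defined on an exhaustion of the model.*

*Proof.* Outside $\{t\ge t_0\}$, the metric and the weight are independent of $j$, and the claims follow from (2.1). Two overlapping regions remain.

*The region $t_0\le t\le2j$.* Consider a point with $\varrho=\lambda$. Choose normal coordinates $y$ on $\Sigma$ at its projection, and a local orthonormal frame of $E$. Rescale by $(x,y,z)=\lambda(\tilde x,\tilde y,\tilde z)$. Then
$$g_j=\tilde x^{-2}(d\tilde x^2+\widetilde G).$$

Work on a set where $\tilde y$ and $\log(\varrho/\lambda)$ are bounded. There, the tensors $\widetilde G-g_{\rm Eucl}$ and $\tilde x^{-1}\partial_{\tilde x}\widetilde G$ are $O(\lambda)$. So are all their derivatives under $\tilde x\partial_{\tilde x}$, $\partial_{\tilde y}$ and $\partial_{\tilde z}$. This follows from (2.1), from $\hat g=\hat g_0$ along $\Sigma$, and from the fact that the cutoff is a smooth function of $\tilde x^2+|\tilde z|^2$.

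The conformal change formula now gives $\operatorname{Rm}-\operatorname{Rm}_{-1}=O(\lambda\tilde x^2)$, with all covariant derivatives. Since $\rho=\tilde x(\tilde x^2+|\tilde z|^2)^{-1/2}$, this proves (a) and (b). It also proves (c), because $\mathcal E_j=0$ unless $\lambda\le e^{-j}$.

If $t(p_j)\to\infty$ and $t(p_j)\le3j/2$, the same coordinates give convergence to $M_1=\mathbb H^n$. If $t(p_j)$ stays bounded, the first alternative of (d) holds.

*The region $t\ge j+1$.* At a point $y\in\widehat B$, pull back by the exponential map of $\gamma_j$, and trivialize $E$ by radial parallel transport. By (4.1), on any ball of fixed radius, the metric $\gamma_j$, the function $\kappa$ and the connection form differ by $o(1)$ in every $C^m$ from $\gamma_{\kappa(y)}$, $\kappa(y)$ and $0$. This is uniform in $y$.

Thus (4.2) is $o(1)$-close to $M_{\kappa(y)}$ wherever $r$ is bounded. This proves the remaining case of (d), and proves (a)–(c) for $r\le1$.

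For $r\ge1$, write $g_j=dr^2+e^{2r}G_r$. The shape operator $S$ of the level sets equals $u$ on vertical vectors and $v$ on horizontal vectors. By Lemma 3.1, the tensors
$$G_r,\qquad G_r^{-1},\qquad e^{2r}(S-\operatorname{Id})$$
are bounded with all derivatives. They differ by $o(1)$ from those of $M_{\kappa(y)}$, uniformly in $r$.

Apply the Gauss, Codazzi and Riccati equations. They show that the components of $e^{2r}(\operatorname{Rm}-\operatorname{Rm}_{-1})$ in a frame $(\partial_r,e^{-r}\partial_i)$ are bounded, and differ by $o(1)$ from those of the model, again with all derivatives. The model is Einstein, so contraction gives (c). Together with $\Delta r=d+O(e^{-2r})$, the same bounds give (a) and (b). ∎

## 5. Proof of Theorem 4

Put $\delta=\frac32$, and let $L_j$ be the operator $L$ of $g_j$.

**Proposition 5.1.** *For large $j$, the map $L_j:C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ is invertible, and its inverse is bounded uniformly in $j$.*

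*Proof.* The index is zero, and Lemma 4.1(a) gives uniform Schauder estimates. So if the claim fails, there are tensors $h_j$, along a subsequence, with
$$\sup\rho^{-\delta}|h_j|=1,\qquad\|L_jh_j\|_{C^{0,\alpha}_\delta}\to0.$$

*Step 1: the supremum is attained away from infinity.* In constant curvature $-1$, we have $\langle\mathring Rh,h\rangle=|h|^2-(\operatorname{tr}h)^2$. So by Lemma 4.1(b), the function $f=|h_j|$ satisfies
$$(-\Delta-2-C\rho)f\le|L_jh_j|\qquad\text{where }f>0.$$
The same lemma gives $-\Delta\rho^s=(s(d-s)+O(\rho))\rho^s$. For $s=\frac54$ and $s=\frac32$ we have $s(d-s)\ge\frac{35}{16}$. Hence there is $\rho_0>0$, independent of $j$, such that for both exponents
$$(-\Delta-2-C\rho)\rho^s\ge\tfrac18\rho^s\qquad\text{on }\{\rho\le\rho_0\}.$$

The quotient $f/(\rho^{3/2}+\eta\rho^{5/4})$ tends to zero at the boundary. Examine its maximum and let $\eta\to0$. This gives
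$$1\le\max\Big\{8\sup\rho^{-\delta}|L_jh_j|,\ \max_{\rho\ge\rho_0}\rho^{-\delta}|h_j|\Big\}.$$
So for large $j$, the supremum of $\rho^{-\delta}|h_j|$ is attained at a point $p_j$ with $\rho(p_j)\ge\rho_0$.

*Step 2: passing to a limit.* By Lemma 4.1(d) and elliptic estimates, a subsequence converges to a nonzero solution of $Lh=0$ with $|h|\le\rho^\delta$. It is defined either on a model or on $(X,g)$. Lemma 3.3 excludes the models, because $b$ is comparable to $\cosh r$.

On $X$, put $\nu=\frac14-\frac d2$. Near $\Sigma$ we have $|h|\le(x/\varrho)^{3/2}$, so
$$\int x^{-2\nu}|h|^2\,dv_g\le C\int x^{3/2}\varrho^{-3}\,dx\,dz\,dy\le C\int\varrho^{-3/2}\,dx\,dz\,dy<\infty .$$
The last integral converges because $(x,z)$ ranges over $q+1\ge2$ dimensions. Away from $\Sigma$, the integral converges because $|h|\le Cx^{3/2}$.

The derivatives of $h$ obey the same pointwise bounds, so $h\in x^\nu H^2$. Since $|\nu|<d/2$, Lee's theorem puts $h$ in the $L^2$ kernel. This contradicts nondegeneracy. ∎

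**Solving the equation.** We use the Bianchi gauge, as in [Bi]. Let $\mathfrak B_gh=\delta_gh+\frac12\nabla\operatorname{tr}_gh$, where $\delta_g=-\operatorname{div}_g$. Define
$$\Phi_j(h)=\operatorname{Ric}(g_j+h)+d\,(g_j+h)+\delta^*_{g_j+h}\mathfrak B_{g_j}h=\mathcal E_j+\tfrac12L_jh+\mathcal N_j(h).$$
The remainder $\mathcal N_j$ is a universal expression in $h$, $\nabla h$ and $\nabla^2h$ that vanishes to second order. Since $\rho\le1$, for small $h$ and $h'$ we have
$$\|\mathcal N_j(h)-\mathcal N_j(h')\|_{C^{0,\alpha}_\delta}\le C\big(\|h\|_{C^{2,\alpha}_\delta}+\|h'\|_{C^{2,\alpha}_\delta}\big)\|h-h'\|_{C^{2,\alpha}_\delta}.$$

By Lemma 4.1(c) and Proposition 5.1, the map $h\mapsto-2L_j^{-1}(\mathcal E_j+\mathcal N_j(h))$ is a contraction on a ball of radius $C\varepsilon_j$ when $j$ is large. Its fixed point $h_j$ solves $\Phi_j(h_j)=0$, and it is smooth in the interior by elliptic regularity.

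Put $g'=g_j+h_j$ and $\omega=\mathfrak B_{g_j}h_j$. Applying $\mathfrak B_{g'}$ to the equation gives $\nabla^*\nabla\omega-\operatorname{Ric}_{g'}(\omega)=0$. We have $\operatorname{Ric}_{g'}<0$, and $|\omega|\to0$ at infinity. The maximum principle gives $\omega=0$, so $g'$ is Einstein.

Interior estimates give $g'\to g$ in $C^i(\mathcal K)$. Statement (i) follows from Lemma 4.1(b) and (d), from (3.6), and from $\|h_j\|_{C^2}\to0$.

**Regularity at infinity.** Fix a large $j$. By the expansions of $g_j$, the tensor $\mathcal E_j$ is a smooth tensor on the compact manifold $X'$ plus an element of $C^{0,\alpha}_3$. Smooth 2-tensors have $g_j$-norm $O(\rho^2)$, and $2$ is not an indicial root. Hence there is a smooth tensor $h^{(2)}$ on $X'$ with $L_jh^{(2)}+2\mathcal E_j\in C^{0,\alpha}_3$.

Also $\mathcal N_j(h_j)\in C^{0,\alpha}_3$, so $L_j(h_j-h^{(2)})\in C^{0,\alpha}_{5/2}$. By Lee's theorem, $L_j$ is invertible at both weights $\frac32$ and $\frac52$. Therefore $h_j-h^{(2)}\in C^{2,\alpha}_{5/2}$.

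It follows that $\rho^2g'$ is $C^{2,1/2}$ up to the boundary, with the same smooth boundary metric as $\rho^2g_j$. So $g'$ is PE.

**Nondegeneracy.** The operator $L_{g'}-L_j:C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ has norm $O(\varepsilon_j)$. Hence $L_{g'}$ is injective on $C^{2,\alpha}_\delta$, and by Lee's theorem its $L^2$ kernel is zero.

**Proof of (ii).** Now $l\ge2$. Let $\theta(\kappa)=\lim_{r\to\infty}a/b$. By (3.7), $\kappa\theta^2\le1$.

Represent the new conformal infinity by the metric $\hat g_j$ that equals $\theta^2g_S+\gamma_j$ on $\{t\ge j+1\}$ and is induced by $\rho^2g_j$ elsewhere. Let
$$\mathcal Y=-\tfrac{4(d-1)}{d-2}\Delta+\operatorname{Scal}$$
be its conformal Laplacian.

On $\{t\ge j/2\}$, the metric $\hat g_j$ is locally $o(1)$-close to $\theta^2g_{S^l}+\gamma_\kappa$. The function $\zeta=w^{-(k-1)/2}$ satisfies $-\Delta\zeta/\zeta=\frac14(k-1)^2\kappa+o(1)$. Therefore
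$$\frac{\mathcal Y\zeta}{\zeta}=\frac{l(l-1)}{\theta^2}-\frac{(k-1)(l-1)}{d-2}\,\kappa+o(1)\ge\frac{(l-1)^2}{\theta^2}+o(1).$$
This positive supersolution gives $\int f\mathcal Yf\ge c\int f^2$ for $f$ supported in $\{t>j/2\}$, with $c>0$ independent of $j$.

Outside $\{t\ge j\}$ we have $\hat g_j=(\rho/x)^2\hat g$, and $\rho/x$ is comparable to $1/\operatorname{dist}(\cdot,\Sigma)$. Hardy's inequality in codimension $q\ge3$, together with positivity of $[\hat g]$, gives
$$\int(\rho/x)^2f^2\,dv_{\hat g}\le C\int f\,\mathcal Y_{\hat g}f\,dv_{\hat g}.$$
By conformal covariance, $\int f\mathcal Yf\ge c\int f^2$ also holds for $f$ supported in this region.

Choose functions $\chi_1,\chi_2$ of $t$, supported in the two regions, with $\chi_1^2+\chi_2^2=1$ and gradients $O(1/j)$. Apply the two inequalities to $\chi_1f$ and $\chi_2f$. This gives $\int f\mathcal Yf\ge(c-Cj^{-2})\int f^2$ for every $f$, so $\mathcal Y$ is positive for large $j$. Theorem 4 is proved. ∎

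## 6. Hyperbolic 3-manifolds in the 4-sphere

**Proposition 6.1.** *For every $R$, there is a closed connected hyperbolic 3-manifold that embeds smoothly in $S^4$ and has injectivity radius at least $R$ at some point.*

Purcell and Souto [PS] proved a related result on large balls in knot complements. We give a direct construction with reflection groups.

*Proof.* *Step 1: a large polyhedron.* Start with the right-angled ideal cuboctahedron in $\mathbb H^3$. Colour its squares black and its triangles white. Adjacent faces then have different colours, and every black face has an even number of sides.

Doubling across a face gives another right-angled ideal polyhedron with these two properties. Indeed, an $s$-gon adjacent to the mirror merges with its image to form a $(2s-2)$-gon.

Fix an interior point $p$. Keep doubling across faces whose planes meet the closed ball $\overline B(p,R+1)$. Only finitely many mirrors of the original reflection group meet this ball. Each is used at most once, since afterwards it cuts the interior. So the process ends with a polyhedron $\mathcal P$ that contains the ball in its interior.

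*Step 2: Dehn filling.* Replace each ideal vertex of $\mathcal P$ by a *new edge* between the two white faces at that vertex. Label the new edges $m$ and the old edges $2$. Call the resulting labelled combinatorial polyhedron $\mathcal P_m$. Its black faces are disjoint. Each vertex lies on exactly one black face and exactly one new edge.

Let $\mathcal O$ and $\mathcal O_m$ be the orientable orbifolds obtained by doubling $\mathcal P$ and $\mathcal P_m$ along their boundaries. Then $\mathcal O_m$ is an orbifold Dehn filling of $\mathcal O$: each pillowcase cusp is filled, with core of order $m$.

Thurston's Dehn filling theorem for orbifolds ([DM]; see also [BP, Appendix B]) says that $\mathcal O_m$ is hyperbolic for large $m$ and converges geometrically to $\mathcal O$. This deformation is described in terms of polyhedra in [Ko]. Fix $m$ so large that the regular part of $\mathcal O_m$ contains an embedded hyperbolic ball of radius $R$. It remains to find a manifold cover of $\mathcal O_m$ that embeds in $S^4$.

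*Step 3: a curve through all the new edges.* In each black face, join the vertices in pairs by disjoint arcs through the interior. Together with the new edges, these arcs form disjoint circles. Choose the arcs so that the number of circles is least.

Suppose there is more than one circle. The union of the black faces and the new edges is connected, so some black face contains arcs from different circles. Two such arcs border a common region of that face. A band move in this region merges their circles, which contradicts minimality.

So there is a single circle. It divides $\partial\mathcal P_m$ into two discs $D_1$ and $D_2$. Each white face lies in one of them, and the two white faces along a new edge lie in different discs.

*Step 4: the embedding.* Let $\Gamma$ be the dihedral reflection group of order $2m$ acting on $S^3$. Its chamber is a ball bounded by two discs that meet at angle $\pi/m$. Identify $(\mathcal P_m,D_1,D_2)$ piecewise linearly with this chamber and its two walls. Then push the interiors of the black faces slightly into the chamber.

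Now $\mathcal P_m$ meets the walls exactly in its white faces, and it meets the axis exactly in its new edges. Hence $\Omega=\Gamma\cdot\mathcal P_m$ is a compact connected 3-manifold in $S^3$. Its boundary is nonempty and consists of the translates of the black faces.

Let $N$ be the double of $\Omega$. The group $\Gamma\times\mathbb Z/2$ acts on $N$, and the quotient is the reflection orbifold $\mathcal P_m$. So $N$ is a manifold cover of $\mathcal O_m$. Finally,
$$N=\partial(\Omega\times[0,1])\subset\mathbb R^3\times\mathbb R .$$
After smoothing $\partial\Omega$ and rounding corners, this embedding is smooth. ∎

## 7. Proofs of Theorems 1–3

Theorem 4(A) attaches handles of index $1,\dots,n-2$. A 0-handle is added by taking a disjoint copy of $\mathbb H^n$. Nondegeneracy is preserved, so these steps can be iterated. Together with statement (ii), this proves **Theorem 2(a)**.

The next proposition deals with 3-handles in dimension four.

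**Proposition 7.1.** *Let $W\subset\operatorname{int}K$ be compact 4-manifolds, with $W$ possibly empty, such that every component of $K\setminus\operatorname{int}W$ meets $\partial K$. Let $g$ be a nondegenerate PE metric on $W$, and let $U$ be a neighbourhood of $\partial K$ disjoint from $W$. Fix a compact $\mathcal K\subset\operatorname{int}W$, an integer $i$ and $\varepsilon>0$.*

*Then there is a manifold $W'$, obtained from $K$ by deleting open tubular neighbourhoods in $U$ of finitely many properly embedded arcs, that has a nondegenerate PE metric $g'$. This metric satisfies $\|g'-g\|_{C^i(\mathcal K)}<\varepsilon$ and statement (i) of Theorem 4.*

*Proof.* By the hypothesis on components, $K$ is obtained from $W$ by attaching handles of index at most three, in order of increasing index. We apply Theorem 4 finitely many times, allowing the error $2^{-s}\varepsilon$ at the $s$-th step. All identifications fix $\mathcal K$.

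First attach the handles of index at most two. Then treat the 3-handles in turn. Let $H=D^3\times[-1,1]$ be one of them. It is attached along $S^2\times[-1,1]$, and its faces $D^3\times\{\pm1\}$ lie in $\partial K$.

By Proposition 6.1, choose $N\subset S^4$ with a ball large enough for Theorem 4(B). Remove a small 4-ball centred at the marked point, and identify its complement in $S^4$ with $H$. This embeds $N^\circ$ properly in $H$, with boundary $S^2\times\{0\}$. Use Theorem 4(B) to attach a thin neighbourhood $N^\circ\times[-\eta,\eta]\subset H$.

The rest of $H$ has two components $A_\pm$. Each is a connected relative cobordism from the part already attached to the face $D^3\times\{\pm1\}$. So each has a handle decomposition without 4-handles. Attach all its handles of index at most two.

Only the 3-handles of $A_\pm$ are now missing, and their cocores are arcs. So, up to isotopy, we have filled all of $H$ except for tubular neighbourhoods of finitely many disjoint arcs. *Each arc has both ends on the same face of $H$.*

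Since $H$ is contractible, these arcs are homotopic, relative to their endpoints, to disjoint arcs arbitrarily close to the faces. In dimension four, a generic homotopy of a system of arcs is an isotopy. By isotopy extension within $H$, we may therefore assume that the deleted tubes lie in $U$. ∎

### Proof of Theorem 1

Let $M$ be the given manifold. Call a compact codimension-zero submanifold *full* if no component of its complement has compact closure. Every compact subset of $M$ lies in the interior of a full submanifold.

If $W\subset\operatorname{int}K$ and both are full, then Proposition 7.1 applies. The resulting $W'$ is again full, because each deleted tube is joined to $M\setminus K$.

Starting from the empty set, we obtain an exhaustion of $M$ by full submanifolds $W_i\subset\operatorname{int}W_{i+1}$, with nondegenerate PE metrics $g_i$. We make the choices as follows.

Fix $p\in\operatorname{int}W_1$. Once $g_i$ is constructed, choose a compact set $\mathcal K_i\subset\operatorname{int}W_i$ that contains $W_{i-1}$ and the closed $g_i$-ball of radius $i$ about $p$. This is possible because $g_i$ is complete. Then choose $g_{i+1}$ so that, on $\mathcal K_i$,
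$$\|g_{i+1}-g_i\|_{C^i}\le2^{-i},\qquad g_{i+1}\ge e^{-2^{-i}}g_i .$$
The norm is taken with respect to a fixed background metric on $M$.

The metrics $g_i$ converge smoothly on compact sets to a tensor $g$, and $g\ge e^{-2}g_i$ on $\mathcal K_i$. So $g$ is a metric with $\operatorname{Ric}=-3g$. A curve from $p$ that leaves $\mathcal K_i$ has $g$-length at least $i/e$. Hence $g$ is complete.

Allowing the error $2^{-i}\varepsilon$ in statement (i) at stage $i$ gives the curvature bounds. ∎

The same limiting argument proves **Theorem 2(c)**. Take the $W_i$ to be regular sublevel sets of the Morse function, and use only Theorem 4(A).

### Proof of Theorem 2(b)

Necessity is clear. For the converse we first prepare suitable hyperbolic manifolds.

Closed hyperbolic $d$-manifolds exist for every $d$, and each has a stably parallelizable finite cover [Su]. By residual finiteness, there are such manifolds $N$ with arbitrarily large injectivity radius. Their characteristic numbers vanish, so they bound oriented manifolds.

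We claim that such an $N$ can be turned into $S^d$ by attaching $n$-dimensional handles of index at most $n-2$. Take a connected oriented cobordism from $S^d$ to $N$ without handles of index $0$ or $n$. The level after its 1-handles is a connected sum of copies of $S^1\times S^{d-1}$. The same level arises from $S^d$ by attaching trivial $(d-1)$-handles, so use these instead. All indices now lie in $[2,n-1]$. Read from $N$, they lie in $[1,n-2]$, which proves the claim.

Now let $Y=\partial K$, where $K$ has no closed components. Decompose $K$ without $n$-handles, and build it with Theorem 4, replacing each $(n-1)$-handle by a piece $N^\circ\times[-1,1]$ with $N$ as above. The result is a nondegenerate PE manifold. Its boundary is the connected sum of $Y$ with finitely many such manifolds $N$.

In each summand, attach the handles provided by the claim, away from the connected sum disc. The boundary becomes $Y$. ∎

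### Proof of Theorem 3

Build $X\times F$ by applying Theorem 4(A) in dimension $n+m\ge4$. A handle of $X$ of index $s$, including $s=0$, corresponds to $B=D^s\times F$ and $q=n-s\ge2$. We check that each step preserves the warped product form.

Let $\mathcal W$ be the linear space of tensors $h+\phi\,g_F$, where the tensor $h$ and the function $\phi$ are pulled back from the base. Suppose the current PE metric lies in $\mathcal W$. Its conformal infinity then has a product representative $\hat g+g_F$.

Let $x_0$ be a defining function on the base that induces this representative. Near the boundary, the function $x$ in (2.1) is given by
$$\log x=\lim_{\eta\to0}\big(\operatorname{dist}(\cdot,\{x_0=\eta\})+\log\eta\big).$$
So $x$ is a function on the base, and the collar in (2.1) respects the product with $F$. Choose $g_B$ to be a product with $g_F$, and pull back the connection and $\rho$ from the base. Then $g_j\in\mathcal W$.

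Because $g_F$ is Einstein, $\Phi_j$ maps $\mathcal W$ to $\mathcal W$. Hence so do $L_j$ and $\mathcal N_j$.

Let $\Pi$ be the $L^2$-orthogonal projection onto $\mathcal W$. It averages the base block and the fibre trace over $F$, so it also acts on the weighted Hölder spaces. Since $L_j$ is formally self-adjoint and preserves $\mathcal W$, it commutes with $\Pi$. Thus $L_j^{-1}$ preserves $\mathcal W$.

The iteration in Section 5 therefore stays in $\mathcal W$, and $g'$ is a warped product. Its base is complete because the total space is. Its warping function tends to infinity at the boundary, so it is nonconstant. ∎
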